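\documentclass[a4paper,leqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{THA}{Theorem A}
\newtheorem*{THB}{Theorem B}
\newtheorem*{THC}{Theorem C}
\newtheorem*{THD}{Theorem D}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Gr}{Gr}
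\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\length}{length}

\title{On the maximal variation problem and general projections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 14J10; Secondary: 14N05, 14B05, 13E10.}
\keywords{Maximal variation, linear sections, general projections, non-uniruled varieties, Lefschetz properties.}

\begin{document}

\begin{abstract}
Let $X$ be a smooth non-uniruled projective variety of dimension $n$, embedded by any very ample line bundle. We prove that its linear sections of dimension $m$ have maximal variation, even birationally, as soon as $n\leq m(m+3)/2$, and we bound the failure of maximal variation for the remaining values of $m$. If $n<m(m+1)/2$, the birational class of a general section determines it up to the projective automorphisms of $X$. We also show that the smooth hyperplane sections which move in isotrivial families form a locus of codimension at least $n-1$. The proofs combine a rigidity argument with a study of the singular fibres of general projections.
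\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a smooth complex projective variety of dimension $n\geq2$, let $L$ be a very ample line bundle on $X$ and put $V=H^0(X,L)$. Write $n=m+c$ with $m,c\geq1$. The linear sections of $X$ of dimension $m$ and codimension $c$ are parametrized by an open subset of the Grassmannian $\Gr(c,V)$. They have \emph{maximal variation} if a general one is isomorphic to only finitely many others, and \emph{maximal birational variation} if it is birational to only finitely many smooth ones.

Most of what is known concerns hyperplane sections; see Beauville \cite{Beau} for the problem and several classes of examples. K3 surfaces were treated by Dutta and Huybrechts \cite{DH} and by Bakker \cite{Bak}, and all smooth hypersurfaces of degree at least $4$ by Boij, Migliore, Mir\'o-Roig and Nagel \cite{BMMN}. Our starting point is the main theorem of Bricalli and Pirola \cite[Theorem A]{BP}: hyperplane sections have maximal variation if $h^{n,0}(X)>0$ and $h^{n-1,0}(X)=0$. In \cite[Section 5]{BP} they ask about sections of higher codimension, about the degree of the modular map, and about the size of the locus covered by isotrivial families.

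In higher codimension, the results that we know of concern hypersurfaces. Patel \cite{Pat} studies the general hypersurface. Patel, Riedl and Tseng \cite{PRT} prove maximal variation for the $k$-plane sections of any smooth hypersurface of degree $d\geq N+3$ in $\bP^N$ when $k\geq 2N/3$, and for smaller $k$ when $d$ is larger.
\medskip

Our main result applies to every embedding of every non-uniruled manifold, and reaches sections of dimension about $\sqrt{2n}$.

\begin{THA}[Theorem \ref{THM:main}]
Assume that $X$ is not uniruled. If
$$c\leq\binom{m+1}{2},$$
for instance if $m\geq\sqrt{2n}-1$, then the linear sections of $X$ of dimension $m$ have maximal birational variation. For larger $c$, the smooth sections birational to a general one form a family of dimension at most $c-\binom{m+1}{2}$.
\end{THA}

The inequality always holds for $c=1$, and a variety with $h^{n,0}>0$ is not uniruled, so Theorem A contains \cite[Theorem A]{BP}. Its main content is the range $c\geq2$, where the singularities of the embedded variety matter: for every $c\geq2$ maximal variation fails on hypersurfaces with quotient singularities whose desingularizations have $h^{n,0}=1$ and $h^{n-1,0}=0$ (Example \ref{EX:singular}). We expect the conclusion to hold for smooth non-uniruled $X$ with no restriction on $m\geq1$, but we do not prove this; see Section \ref{SEC:open}.

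Here is the idea. In place of the Lefschetz pencil of \cite{BP} we use the fibres of a general projection $X\dashrightarrow\bP^c$. They form a complete family of sections through a common point $x$. If each fibre $Y$ had a one-parameter family of birational maps $\phi$ to other sections, the triples $(Y,\phi,y)$ with $y\in Y$ would depend on $n+1$ parameters. Hence $\phi(y)$ would be constant, equal to a very general point of $X$, along some curve of triples. Pluricanonical forms then give a line bundle on the compactified curve which has sections, because $x$ is fixed, and whose dual has sections, because $\phi(y)$ is fixed. This forces the triple to be constant. The delicate step is to extend the map to $X$ across the singular fibres, near the point $y$. We show, by a transversality argument in the style of Mather \cite{Mat}, that in the stated range all fibres are so mildly singular that their smoothings have canonical singularities. By a theorem of Hacon and McKernan \cite{HM}, an indeterminacy would then produce a rational curve through a very general point of $X$, as in Mori's bend and break.
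\medskip

The same argument applies to the other two questions of \cite{BP} mentioned above. With one more dimension, the modular map is generically injective modulo automorphisms.

\begin{THB}[Theorem \ref{THM:degree}]
Assume that $X$ is not uniruled and that $c<\binom m2$, for instance that $m\geq\sqrt{2n}$. Then every birational map from a general linear section of dimension $m$ to a smooth linear section of the same dimension is induced by a projective automorphism of $X$.
\end{THB}

For hyperplane sections, maximal variation persists outside a small subset.

\begin{THC}[Theorem \ref{THM:locus}]
Assume that $X$ is not uniruled. The smooth members of $|L|$ which are birational to infinitely many smooth members of $|L|$ form a subset of codimension at least $n-1$.
\end{THC}

Finally, for hypersurfaces Theorem A gives an iterated form of the weak Lefschetz property of \cite[Theorem D]{BP}.

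\begin{THD}[Corollary \ref{COR:lefschetz}]
Let $R_f$ be the Jacobian ring of a smooth hypersurface of degree $d\geq n+2$ in $\bP^{n+1}$, and let $\ell_1,\dots,\ell_c$ be general linear forms, with $c\leq\binom{m+1}{2}$. Then multiplication by $\ell_c$ on $R_f/(\ell_1,\dots,\ell_{c-1})$ is injective from degree $d-1$ to degree $d$.
\end{THD}

Section \ref{SEC:prelim} sets up the families of maps and the class of singularities that we use. Theorem A is proved in Section \ref{SEC:main}, and Theorems B and C in Section \ref{SEC:modular}. Section \ref{SEC:hyp} contains Theorem D and the singular example, and Section \ref{SEC:open} lists what remains open.

\section{Notation and Preliminaries}\label{SEC:prelim}

We keep the notation $X,L,V,n,m,c$ of the Introduction. \emph{Until the end of Section \ref{SEC:modular}, $X$ is not uniruled.} Thus no rational curve passes through a very general point of $X$, and $K_X$ is pseudo-effective \cite{BDPP}.

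Let $G=\Gr(c,V)$ be the Grassmannian of $c$-dimensional subspaces, and let $Y_W\subset X$ be the zero scheme of $W\in G$. A point $y\in Y_W$ is called \emph{singular} if $ds(y)=0$ for some nonzero $s\in W$. Let $U\subset G$ be the open set where $Y_W$ has no singular point; there $Y_W$ is smooth and connected of dimension $m$. A morphism $S\to G$ gives a family $\cY_S\subset S\times X$, with projections
$$\pi:\cY_S\to S,\qquad p:\cY_S\to X.$$

Since $K_X+cL$ is big, the general $Y_W$ is of general type, and by semicontinuity so is $Y_W$ for every $W\in U$. By \cite{Siu} and \cite{BCHM}, the canonical models of these varieties form a flat canonically polarized family over $U$. The associated Isom scheme is a scheme of finite type
$$\cI\longrightarrow U\times U$$
whose points are the triples $(W,W',\phi)$, where $\phi:Y_W\dashrightarrow Y_{W'}$ is birational. This morphism has finite fibres, because a variety of general type has finitely many birational automorphisms.

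\begin{definition}
The \emph{defect} $\delta$ is the dimension of the set of $W'\in U$ such that $Y_{W'}$ is birational to $Y_W$, for $W$ general. Maximal birational variation means that $\delta=0$.
\end{definition}

\begin{lemma}\label{LEM:dominant}
The largest dimension of a component of $\cI$ dominating the first factor $U$ is $\dim G+\delta$. Every such component of this dimension also dominates the second factor.
\end{lemma}

\begin{proof}
The two fibres of the projections $\cI\to U$ through a point $(W,W',\phi)$ both have the dimension of the set of smooth sections birational to $Y_W$. This is $\delta$ if $W$ is general, and both assertions follow.
\end{proof}

We shall need to restrict birational maps to smaller sections. The next definition records the property that survives restriction. Let $A$ be a line bundle on $X$ whose global sections embed a dense open subset $X_A\subset X$.

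\begin{definition}\label{DEF:Afamily}
An \emph{$A$-family} of sections of dimension $m$ consists of an irreducible variety $\Gamma$, a morphism $\Gamma\to U$, $\gamma\mapsto W_\gamma$, open subsets $\cY_\Gamma^*\subset\cY^\circ_\Gamma\subset\cY_\Gamma$, a morphism $\psi:\cY^\circ_\Gamma\to X$ and an isomorphism $\theta:\psi^*A\to p^*A$ over $\cY^*_\Gamma$, such that:
\begin{enumerate}
\item the complement of $\cY^\circ_\Gamma$ has codimension at least $2$ in every fibre of $\pi$;
\item $\cY^*_\Gamma$ meets every fibre of $\pi$, and both $p$ and $\psi$ map it into $X_A$;
\item for every $u\in H^0(X,A)$, the sections $\theta(\psi^*u)$ of $p^*A$ and $\theta^{-1}(p^*u)$ of $\psi^*A$ extend to $\cY^\circ_\Gamma$.
\end{enumerate}
We write $\phi_\gamma:Y_{W_\gamma}\dashrightarrow X$ for the map induced by $\psi$.
\end{definition}

The pull-back of an $A$-family to an irreducible variety is again an $A$-family.

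\begin{lemma}\label{LEM:Afamily}
Let $A=\cO_X(\nu(K_X+cL))$ with $\nu$ large. Let $\Gamma\subset\cI$ be an irreducible locally closed subvariety such that the sources $Y_W$ of its points cover a dense subset of $X$, and so do the targets $Y_{W'}$. Then the maps parametrized by a dense open subset of $\Gamma$ form an $A$-family.
\end{lemma}

\begin{proof}
Let $\cY_\Gamma$ and $\cY'_\Gamma$ be the families of sources and targets, with projections $p,p'$ to $X$. After shrinking, $\Gamma$ is smooth and the two tautological bundles on it are trivial. By adjunction, $p^*A$ and $p'^*A$ are then the $\nu$-th powers of the relative canonical bundles. Shrinking again, the maps $\phi$ are induced by a birational map $\Phi:\cY_\Gamma\dashrightarrow\cY'_\Gamma$ over $\Gamma$ whose domain $\cY^\circ_\Gamma$ satisfies (1). Put $\psi=p'\circ\Phi$, and let $\theta$ be the $\nu$-th power of the relative Jacobian of $\Phi$. The covering assumption gives (2), after a last shrinking. Condition (3) holds because pull-back by $\Phi$ is a bijection on regular relative $\nu$-canonical forms.
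\end{proof}

We now describe the singular sections that we allow.

\begin{definition}\label{DEF:mild}
A section $Y=Y_W$ is \emph{mild} if it is integral of dimension $m$ and the following holds at each singular point. Write the germ of $Y$ as $\{f_1=\dots=f_k=0\}\subset(\bC^{m+k},0)$, with all $f_i$ of order at least $2$, and let $q_i$ be the quadratic part of $f_i$. Then $\sum z_iq_i$ has rank at least $2k$ for every $z\in\bC^k\setminus\{0\}$.
\end{definition}

This is a constructible condition on $W$. For $m=1$ it says that $Y$ is an integral nodal curve.

\begin{lemma}\label{LEM:canonical}
Let $C$ be a smooth irreducible curve and $C\to G$ a morphism whose image meets $U$ and parametrizes only mild sections. Then $\cY_C$ is a normal variety with canonical singularities.
\end{lemma}

\begin{proof}
The scheme $\cY_C$ is a local complete intersection, so it is enough to show that it has rational singularities \cite[Corollary 5.24]{KM}. Let $y$ be a singular point of a fibre, and let $t$ be a local coordinate on $C$ which vanishes on this fibre. Near $y$, the family is defined by functions $F_1,\dots,F_k$ on a variety $\cM$, smooth over $C$ of relative dimension $m+k$, where $F_i|_{t=0}=f_i$ are as in Definition \ref{DEF:mild}. Consider
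$$g=z_1F_1+\dots+z_kF_k\qquad\text{on }\ \cM\times(\bC^k\setminus\{0\}).$$
By \cite[Theorem 1.1 and Corollary 1.7]{CDMO}, the complete intersection $\{F_1=\dots=F_k=0\}$ has rational singularities if and only if the minimal exponent $\widetilde\alpha(g)$ is greater than $k$. As $g$ is homogeneous in $z$ and we may shrink $\cM$, it suffices to check this at the points $(y,z)$.

At such a point, choose coordinates $x_1,\dots,x_{m+k}$ along the fibres of $\cM\to C$ so that the Hessian of $g$ in $x_1,\dots,x_{2k}$ is nondegenerate. The Morse lemma with parameters gives
$$g=u_1^2+\dots+u_{2k}^2+h(x_{2k+1},\dots,x_{m+k},t,z).$$
If $h$ were identically zero, $\{g=0\}$ would have singular points with $t\neq0$. These would lie over singular points of $\cY_C$, which is impossible since the nearby fibres are smooth. So $h\neq0$, and the Thom--Sebastiani formula \cite[Theorem 0.8]{Sai} gives $\widetilde\alpha(g)=k+\widetilde\alpha(h)>k$ at this point.
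\end{proof}

\section{General projections and variations}\label{SEC:main}

This section is devoted to the proof of the following statement.

\begin{theorem}\label{THM:main}
Let $X$ be a smooth non-uniruled projective variety of dimension $n=m+c$, with $m,c\geq1$, and let $L$ be very ample. The defect of the linear sections of dimension $m$ satisfies
$$\delta\leq\max\Big\{0,\;c-\binom{m+1}{2}\Big\}.$$
\end{theorem}

We first construct large complete families of mild sections, and then show that maps are rigid over such families.

\subsection{The fibres of a general projection}
In this subsection $V$ may be any subspace of $H^0(X,L)$ which embeds $X$. We begin with hyperplane sections. The last step of the next proof is a case of the $2$-connectedness theorem of Van de Ven \cite{VdV}.

\begin{lemma}\label{LEM:hyperplanes}
The hyperplane sections which are not mild have codimension at least $n$ in $\bP(V)$.
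\end{lemma}

\begin{proof}
Let $s_t$ be an arc in $V$, with $s_t$ singular at a point $y_t$ of its zero locus. Differentiating at $t=0$ shows that $\dot s(y_0)=0$ and that $d\dot s(y_0)$ lies in the image of the Hessian of $s_0$ at $y_0$. If this Hessian has rank at most $1$, we obtain at least $n$ independent conditions on $\dot s$, because $V$ generates $1$-jets. By generic smoothness, the sections having such a singular point have codimension at least $n$. The equation $\dot s(y_0)=0$ shows in the same way that the sections singular at $n$ linearly independent points have codimension at least $n$.

Let $Y$ be a section outside these two loci. It is reduced and satisfies the rank condition, so we only have to show that it is irreducible. Suppose that $Y=Y_1+Y_2$ with $Y_i$ effective and nonzero. The intersection $Y_1\cap Y_2$ is not empty, and the rank condition shows that $Y_1$ and $Y_2$ are smooth and transversal along it. It has dimension $n-2$ and does not contain $n$ independent points, so it is a linear space.

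On a general surface section $S$ of $X$, which is not uniruled, we thus get a reduced hyperplane section $C_1+C_2$ with $C_1\cdot C_2=1$. Then $C_i^2=\deg C_i-1\geq0$, and $C_1^2\,C_2^2\leq1$ by the Hodge index theorem. If some $C_i^2=0$, then $C_i$ is a line whose deformations cover $S$, which is impossible. Otherwise both $C_i$ have degree $2$ and self-intersection $1$. A reduced curve of degree $2$ has arithmetic genus at most $0$, so $K_S\cdot C_i<0$. Hence $K_S\cdot L<0$, which is again impossible.
\end{proof}

The next lemma is the mechanism behind Mather's transversality theorem \cite{Mat}; a formulation in terms of modules, for finite projections, is due to Beheshti and Eisenbud \cite{BE}. Note that an element of $\Hom(W,V)$ defines both a tangent vector to $G$ at $W$ and a global section of $W^*\otimes L$.

\begin{lemma}\label{LEM:mather}
Let $\cZ\to G$ be a morphism from an irreducible variety, and assume that a general $(c+1)$-dimensional subspace of $V$ contains a subspace belonging to its image. Let $z\in\cZ$ be general, with image $W$, and let $\cT\subset\Hom(W,V)$ be the inverse image of the image of $T_z\cZ$ in $T_WG$. If $\cQ$ is a quotient sheaf of $W^*\otimes L$ of finite length in which all elements of $\cT$ vanish, then $\length\cQ\leq c$.
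\end{lemma}

\begin{proof}
The map $\cZ\times V\dashrightarrow\Gr(c+1,V)$, $(z,a)\mapsto W_z+\bC a$, is dominant, so its differential is surjective at a general point. Restricting tangent vectors of the target to $W$, we see that $\cT\to\Hom(W,V/(W+\bC a))$ is surjective. Since $\Hom(W,W)\subset\cT$, this says that
$$\Hom(W,V)=\cT+W^*\otimes a$$
for general $a\in V$. Thus $W^*\otimes V$ and $W^*\otimes a$ have the same image $E$ in $H^0(\cQ)$. We may assume that $\cQ$ is supported in the affine variety $X_a=\{a\neq0\}$. The space $E$ is stable under multiplication by the functions $v/a$, $v\in V$, which generate the algebra $\cO(X_a)$. So $E$ is a submodule of $H^0(\cQ)$. It also generates this module, whence $H^0(\cQ)=E$ has dimension at most $c$.
\end{proof}

\begin{proposition}\label{PROP:projections}
Assume that $c\leq\binom{m+1}{2}$, and let $W^+\subset V$ be a general subspace of dimension $c+1$. Then $Y_W$ is mild for every hyperplane $W\subset W^+$.
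\end{proposition}

\begin{proof}
If $m=1$, then $c=1$ and Lemma \ref{LEM:hyperplanes} applies. Assume that $m\geq2$.

\emph{Step 1: each $Y_W$ is integral of dimension $m$.} Consider the variety of tuples $(W,y_0,\dots,y_c,s_0,\dots,s_c)$, where the $y_i\in Y_W$ are distinct and $s_i\in W\setminus\{0\}$ is singular at $y_i$. As in the proof of Lemma \ref{LEM:hyperplanes}, if $h\in\Hom(W,V)$ comes from a tangent vector to this variety, then $h(s_i)(y_i)=0$ for all $i$. These evaluations define a quotient of $W^*\otimes L$ of length $c+1$. By Lemma \ref{LEM:mather}, applied to each irreducible component, no such $W$ lies in $W^+$. So for $W\subset W^+$ the scheme $Y_W$ has at most $c$ singular points. It is therefore a complete intersection of dimension $m\geq2$ with isolated singularities, hence normal. It is also connected, hence integral.

\emph{Step 2: the rank condition.} Suppose that it fails for some $W\subset W^+$. Then Lemma \ref{LEM:mather} applies to an irreducible variety $\cZ$ of triples $(W,y,s)$ of the following kind. The section $Y=Y_W$ has dimension $m$, and embedding dimension $m+k$ at $y$. The element $s\in W\setminus\{0\}$ is singular at $y$, and its quadratic part on $T_yY$ has rank at most $2k-1$. Both $k$ and this rank are constant on $\cZ$.

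Take a general triple. Choose a basis $s=s_1,\dots,s_c$ of $W$ whose first $k$ elements are singular at $y$. The others cut out a smooth germ, which we identify with $(\bC^{m+k},0)$, with local ring $(\cO,\fm)$. Let $f_1,\dots,f_k\in\fm^2$ be the restrictions of $s_1,\dots,s_k$, with quadratic parts $q_i$. The radical $R$ of $q_1$ has dimension
\begin{equation}\label{EQ:radical}
r\geq m-k+1.
\end{equation}
The module of first order deformations of the germ $(Y,y)$ is
$$T^1=\cO^k\Big/\Big((f_1,\dots,f_k)\cO^k+\sum_{l=1}^{m+k}\cO\,\partial_lf\Big),\qquad f=(f_1,\dots,f_k).$$
It is a quotient of the stalk of $W^*\otimes L$, and the image of $h\in\Hom(W,V)$ is the class of the deformation defined by $h$.

Let $P\subset\cO^k$ consist of the tuples $(h_1,\dots,h_k)$ with all $h_i\in\fm^2$, such that the quadratic part of $h_1$ restricts on $R$ to a linear combination of $q_2|_R,\dots,q_k|_R$. This is a submodule, of colength at least $k(m+k+1)+\binom{r+1}{2}-(k-1)$. It contains $(f_1,\dots,f_k)\cO^k$. It also contains $\fm\,\partial_lf$, since the linear forms $\partial_lq_1$ vanish on $R$. Hence the quotient $\cQ$ of $T^1$ by the image of $P$ is the quotient of $\cO^k/P$ by the linear span of $m+k$ vectors, and
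$$\length\cQ\ \geq\ 1+(k-1)(m+k)+\binom{r+1}{2}\ \geq\ 1+\binom{m+1}{2}\ >\ c.$$
The second inequality holds because $\binom{m+1}{2}-\binom{r+1}{2}\leq(k-1)m$, by \eqref{EQ:radical}.

Along an arc in $\cZ$, the basis and the coordinates above can be chosen holomorphically, with the origin at the moving point $y_t$. The deformation of the germ is then given by functions $f_{i,t}\in\fm^2$, and the quadratic part of $f_{1,t}$ has constant rank. The derivative of a family of quadratic forms of constant rank vanishes on the radical. So $(\dot f_1,\dots,\dot f_k)\in P$. Thus all elements of $\cT$ vanish in $\cQ$, contradicting Lemma \ref{LEM:mather}.
\end{proof}

\subsection{Rigidity}
We return to $V=H^0(X,L)$.

\begin{proposition}\label{PROP:key}
Let $\Gamma$ be an $A$-family, and let $\Pi\subset G$ be a closed subset parametrizing mild sections, all of which pass through a point $x$. Let $C_0\subset\cY^*_\Gamma$ be an irreducible curve lying over $\Pi$. Assume that $(\gamma,x)\in\cY^*_\Gamma$ for some $\gamma\in\pi(C_0)$, and that $\psi(C_0)$ is a point $y'$ lying on no rational curve of $X$. Then:
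\begin{enumerate}
\item $p$ is constant on $C_0$;
\item if $W_\gamma$ is constant for $\gamma\in\pi(C_0)$, then so is $\phi_\gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $C$ be the smooth projective model of $C_0$. We have morphisms $C\to\Pi$ and $y:C\to X$, the latter induced by $p$. By Lemma \ref{LEM:canonical}, the family $\cY=\cY_C$ is normal with canonical singularities. It has two sections,
$$\sigma_x(t)=(t,x),\qquad\sigma_y(t)=(t,y(t)).$$
Over a dense open subset of $C$ we have the pulled back $A$-family. It gives a rational map $\psi:\cY\dashrightarrow X$, whose domain we denote by $\cY^\circ$.

We claim that $\sigma_y(C)\subset\cY^\circ$. Let $\rho:\widetilde\cY\to\cY$ be a resolution on which $\psi$ becomes a morphism. The fibres of a resolution of a variety with canonical singularities are rationally chain connected \cite{HM}. For every $t\in C$, the image of $\rho^{-1}(\sigma_y(t))$ in $X$ contains $y'$, since this is a closed condition which holds for general $t$. As no rational curve passes through $y'$, the image is $\{y'\}$. By Zariski's main theorem, $\psi$ is regular at $\sigma_y(t)$, with value $y'$.

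Regard $\theta$ as a rational section of $p^*A\otimes\psi^*A^{-1}$ on $\cY^\circ$. All fibres of $\pi$ are integral, so the vertical part of its divisor is $-\pi^*D$ for some divisor $D$ on $C$. Thus $\theta$ identifies $\psi^*A$ with $p^*A(\pi^*D)$ at the generic point of every fibre. For $u\in H^0(X,A)$, the rational sections
$$\theta(\psi^*u)\ \text{ of }\ p^*A(\pi^*D),\qquad\theta^{-1}(p^*u)\ \text{ of }\ \psi^*A(-\pi^*D)$$
therefore have no vertical poles. They have no horizontal poles by conditions (1) and (3) of Definition \ref{DEF:Afamily}. By normality, the first is regular on $\cY$ and the second on $\cY^\circ$. Now $p^*A$ is trivial along $\sigma_x$, and $\psi^*A$ is trivial along $\sigma_y$. Restricting to these sections, we obtain linear maps
$$H^0(X,A)\to H^0(C,\cO_C(D)),\qquad H^0(X,A)\to H^0(C,\cO_C(-D)).$$
For general $t$, the points $\sigma_x(t)$ and $\sigma_y(t)$ map into $\cY^*_\Gamma$. Hence both linear maps are nonzero, and the corresponding linear systems define the maps $t\mapsto\phi_t(x)$ and $t\mapsto y(t)$, followed by the embedding of $X_A$. As $D$ and $-D$ both have nonzero sections, $D\sim0$. So $y(t)$ and $\phi_t(x)$ are constant. This proves (1).

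In the situation of (2), we can replace $\Pi$ by the single point $W_\gamma$, and $x$ by a general point of $Y_{W_\gamma}$. Then $\phi_t(x)$ is independent of $t$ for general $x$, which proves (2).
\end{proof}

\begin{proposition}\label{PROP:rigidity}
Put $j=\min\{c,\binom{m+1}{2}\}$. Let $\Gamma$ be an $A$-family such that $\Gamma\to G$ and $\psi$ are dominant. Then a very general point of $\Gamma$ lies on an irreducible subvariety of dimension at least
$$\dim\Gamma-\dim G-(c-j)$$
along which both $W_\gamma$ and $\phi_\gamma$ are constant.
\end{proposition}

\begin{proof}
To a flag $W^-\subset W^+\subset V$ with $\dim W^-=c-j$ and $\dim W^+=c+1$ we attach
$$\Pi=\{W\in G: W^-\subset W\subset W^+\}\cong\bP^j.$$
For a general flag, $Y_{W^-}$ is smooth of dimension $m+j$, and it is either $X$ or a variety of general type. Proposition \ref{PROP:projections}, applied to this variety and to $V/W^-$, shows that all members of $\Pi$ are mild.

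Choose a very general point $(\gamma,y)\in\cY^*_\Gamma$. Then $\psi(\gamma,y)$ lies on no rational curve. Choose the flag to be general subject to $W^-\subset W_\gamma\subset W^+$. Since $\Gamma$ dominates $G$, it is a general flag. Moreover $Y_{W^+}$ is a general hyperplane section of $Y_{W_\gamma}$. So it does not contain $y$, and it contains a point $x$ with $(\gamma,x)\in\cY^*_\Gamma$. All members of $\Pi$ pass through $x$.

As $\Pi$ is locally defined in $G$ by $\dim G-j$ equations, its inverse image in $\cY^*_\Gamma$ has dimension at least $\dim\Gamma-\dim G+j+m$ at $(\gamma,y)$. The fibre of $\psi$ on this inverse image therefore has a component $F$ through $(\gamma,y)$ with
$$\dim F\geq\dim\Gamma-\dim G+j+m-n=\dim\Gamma-\dim G-(c-j).$$
Any other point of $F$ is joined to $(\gamma,y)$ by an irreducible curve in $F$. By Proposition \ref{PROP:key}(1), we have $p(F)=\{y\}$. Since $y\notin Y_{W^+}$, only one member of $\Pi$ passes through $y$. So the section is constant along $F$, and by Proposition \ref{PROP:key}(2) so is the map. The subvariety $\pi(F)\cong F$ has the required properties.
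\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:main}]
By Lemmas \ref{LEM:dominant} and \ref{LEM:Afamily}, there is an $A$-family $\Gamma\subset\cI$ of dimension $\dim G+\delta$ which dominates both factors of $U\times U$. In particular $\psi$ is dominant. At a general point $(W,W',\phi)$ of $\Gamma$, the subspace $W'$ is general, so it is the space of all elements of $V$ vanishing on the image of $\phi$. This point is therefore determined by $W$ and by $\phi:Y_W\dashrightarrow X$. Hence the subvariety given by Proposition \ref{PROP:rigidity} is a point, and $\delta\leq c-j$.
\end{proof}

\section{The modular map}\label{SEC:modular}

\subsection{The general fibre}
Applying Proposition \ref{PROP:rigidity} one dimension lower, we can identify the finitely many sections birational to a general one.

\begin{theorem}\label{THM:degree}
Assume that $c<\binom m2$. If $W\in G$ is general and $W'\in U$, then every birational map $Y_W\dashrightarrow Y_{W'}$ is the restriction of an automorphism of $X$ preserving $L$.
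\end{theorem}

\begin{proof}
Note that $m\geq3$, and that $\delta=0$ by Theorem \ref{THM:main}. So it suffices to treat the general point of each component of $\cI$ dominating the first factor. By Lemmas \ref{LEM:dominant} and \ref{LEM:Afamily}, such a component has a dense open subset $\Gamma$ which is an $A$-family and is \'etale over both factors.

Let $\Gamma^+$ be the variety of pairs $(\gamma,W^+)$ with $W_\gamma\subset W^+$ and $\dim W^+=c+1$. Restricting $\psi$ and $\theta$ to the sections $Y_{W^+}$ makes a dense open subset of $\Gamma^+$ into an $A$-family of sections of dimension $m-1$. It satisfies the assumptions of Proposition \ref{PROP:rigidity}, and the fibres of $\Gamma^+\to\Gr(c+1,V)$ are smooth of dimension $c$. Since $c+1\leq\binom m2$, the proposition shows that $\phi_\gamma|_{Y_{W^+}}$ is constant on the component of the fibre through a very general point of $\Gamma^+$.

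Let $(\gamma,y)\in\cY_\Gamma$ be very general, put $W=W_\gamma$, and let $V_y\subset V$ be the space of sections vanishing at $y$. The kernel of $dp$ at $(\gamma,y)$ is $\Hom(W,V_y/W)$. We have just seen that $d\psi$ vanishes on its subspace $\Hom(W,W^+/W)$, for very general $W^+$ with $W\subset W^+\subset V_y$. These subspaces span the kernel, so $\ker dp\subset\ker d\psi$. Therefore the image of $(p,\psi)$ in $X\times X$ has dimension $n$. Let $\widetilde X$ be a desingularization of its closure. The two projections $p_1,p_2:\widetilde X\to X$ are surjective and generically finite.

Take a general point $(W,W',\phi)\in\Gamma$. By Bertini's theorems (see \cite[Theorem 3.3.1]{Laz}), the schemes $p_1^{-1}(Y_W)$ and $p_2^{-1}(Y_{W'})$ are smooth and irreducible of dimension $m$. Both contain a dense open subset of the graph of $\phi$. So they are one and the same variety $\widetilde Y$, which maps birationally to $Y_W$ and to $Y_{W'}$. Since these sections are general, $p_1$ and $p_2$ are birational, and $\tau=p_2\circ p_1^{-1}$ restricts to $\phi$.

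The normal bundle of $\widetilde Y$ in $\widetilde X$ is isomorphic to the restrictions of both $(p_1^*L)^{\oplus c}$ and $(p_2^*L)^{\oplus c}$. Hence $p_1^*L$ and $p_2^*L$ are isomorphic on $\widetilde Y$. Let $L'$ be the line bundle on $X$ which extends $\tau^*L$. The locus where $p_1^{-1}$ is not defined meets $Y_W$ in codimension at least $2$, so $L'|_{Y_W}\cong L|_{Y_W}$. By the Lefschetz theorem, $\Pic X\to\Pic Y_W$ is injective, and $L'\cong L$. Thus $\tau$ induces an injective, hence bijective, linear map $V\to V$. So $\tau$ is the restriction of a projective transformation.
\end{proof}

\subsection{The isotrivial locus}
Let now $c=1$, so that $G=\bP(V)$. Let $T\subset U$ be the constructible set over which the first projection $\cI\to U$ has infinite fibres. It contains every smooth member of every isotrivial, or birationally isotrivial, irreducible subvariety of $\bP(V)$ of positive dimension.

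\begin{theorem}\label{THM:locus}
The set $T$ has codimension at least $n-1$ in $\bP(V)$.
\end{theorem}

\begin{proof}
Otherwise $T$ contains an irreducible locally closed subset $T_0$ of codimension exactly $n-2$ in $\bP(V)$. There is an irreducible $\Gamma\subset\cI$ dominating $T_0$ with $\dim\Gamma>\dim T_0>0$. Its sources and its targets are nonconstant families of divisors, so both cover dense subsets of $X$. By Lemma \ref{LEM:Afamily} we may assume that $\Gamma$ is an $A$-family, with $\psi$ dominant.

Let $\gamma\in\Gamma$ be very general, with source $Y$, and let $\Pi\subset\bP(V)$ be a general linear subspace of dimension $n-1$ through $W_\gamma$. A general linear subspace of this dimension meets $T_0$, and the corresponding incidence variety is irreducible. So $\Pi$ is general among all linear subspaces of dimension $n-1$. Hence its members are mild by Lemma \ref{LEM:hyperplanes}, and $\Pi\cap\overline{T}_0$ is a curve.

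The base locus of $\Pi$ is cut on $Y$ by $n-1$ general hyperplanes, so it contains a point $x$ with $(\gamma,x)\in\cY^*_\Gamma$. Choose a very general point $y\in Y$. Then $\psi(\gamma,y)$ lies on no rational curve. Also, only finitely many members of $\Pi\cap\overline{T}_0$ pass through $y$, since each component of this curve has a member different from $Y$.

The inverse image of $\Pi$ in $\Gamma$ has dimension at least $2$ at $\gamma$, so its inverse image in $\cY^*_\Gamma$ has dimension at least $n+1$ at $(\gamma,y)$. It therefore contains an irreducible curve $C_0$ through $(\gamma,y)$ contracted by $\psi$. By Proposition \ref{PROP:key}(1), we have $p(C_0)=\{y\}$. By the choice of $y$ the source is constant along $C_0$, and by Proposition \ref{PROP:key}(2) so is the map. Thus $C_0$ is a point, a contradiction.
\end{proof}

\begin{example}
The bound is attained for $n=2$. Let $X=\{w^4=q(x,y,z)\}\subset\bP^3$ be a smooth quartic. A general plane through the point $x=y=z=0$ cuts out a curve $w^4=b(u,v)$, whose isomorphism class depends only on the cross-ratio of the roots of the binary quartic $b$. These planes form a net, so $\dim T=2$.
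\end{example}

\section{Hypersurfaces and Lefschetz properties}\label{SEC:hyp}

Let $f\in\bC[x_0,\dots,x_{n+1}]$ be a form of degree $d$ defining a smooth hypersurface $X$. Let $J_f$ be its Jacobian ideal and $R_f=\bC[x_0,\dots,x_{n+1}]/J_f$. Beauville \cite{Beau} relates the variation of hyperplane sections to the multiplication by a linear form on $R_f$. The same computation works in any codimension.

\begin{corollary}\label{COR:lefschetz}
Assume that $d\geq n+2$ and $c\leq\binom{m+1}{2}$. For general linear forms $\ell_1,\dots,\ell_c$, the map
$$\cdot\,\ell_c:\big(R_f/(\ell_1,\dots,\ell_{c-1})\big)_{d-1}\longrightarrow\big(R_f/(\ell_1,\dots,\ell_{c-1})\big)_{d}$$
is injective.
\end{corollary}

\begin{proof}
The hypersurface $X$ is not uniruled. Consider the map $\iota\mapsto f\circ\iota$, from injective linear maps $\bC^{m+2}\to\bC^{n+2}$ to forms of degree $d$ on $\bC^{m+2}$. It is generically finite, by Theorem \ref{THM:main} and because a nonsingular form of degree at least $3$ has a finite linear stabilizer. So its differential is injective at a general point. This means that if $a_0,\dots,a_{n+1}$ are linear forms with $\sum a_i\,\partial_if\in(\ell_1,\dots,\ell_c)$, then every $a_i$ lies in $(\ell_1,\dots,\ell_c)$.

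Let $g$ be a form of degree $d-1$ with $\ell_cg\equiv\sum a_i\,\partial_if$ modulo $(\ell_1,\dots,\ell_{c-1})$. Modulo this ideal we then have $a_i\equiv\lambda_i\ell_c$ for some $\lambda_i\in\bC$. Dividing by $\ell_c$ gives $g\equiv\sum\lambda_i\,\partial_if$, as required.
\end{proof}

Hypersurfaces also show that the smoothness of $X$ cannot be dropped from Theorem \ref{THM:main}.

\begin{example}\label{EX:singular}
For general $\lambda\in\bC$, let $X\subset\bP^{n+1}$ be defined by
$$f=(x_0+\dots+x_{n+1})^{n+2}-\lambda\,x_0\cdots x_{n+1}.$$
This is the familiar quotient of a smooth Dwork hypersurface by a finite diagonal group preserving the holomorphic $n$-form. A desingularization of $X$ therefore has $h^{n,0}=1$ and $h^{n-1,0}=0$.

Let $W$ be a general space of $c$ linear forms, with $2\leq c\leq n-1$, and let $\Lambda\subset\bP^{n+1}$ be its zero locus. The diagonal matrices $a=(a_0,\dots,a_{n+1})$ such that
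$$\sum(a_i-1)x_i\in W\qquad\text{and}\qquad a_0\cdots a_{n+1}=1$$
form a variety of dimension at least $c-1$. Each of them satisfies $f(ax)=f(x)$ on $\Lambda$, so it maps $X\cap\Lambda$ isomorphically onto $X\cap a\Lambda$. The only diagonal matrices preserving $\Lambda$ are the scalars. Hence the general section of codimension $c$ moves in an isotrivial family of dimension at least $c-1$.
\end{example}

\section{Open questions}\label{SEC:open}

\begin{enumerate}
\item Do the linear sections of a smooth non-uniruled variety have maximal variation in every dimension $m\geq1$? The first case left open by Theorem \ref{THM:main} is that of curves on threefolds, where we only obtain $\delta\leq1$. The numerical assumption enters only through Proposition \ref{PROP:projections}, but that proposition is false without such an assumption: a general projection of a threefold to $\bP^2$ can have cuspidal fibres. After a base change, a cusp can give rise to an elliptic tail rather than a rational one, and non-uniruled varieties can be covered by elliptic curves.
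\item Is the bound of Theorem \ref{THM:locus} attained for some $n\geq3$?
\item Which uniruled varieties have linear sections with maximal variation modulo automorphisms? Proposition \ref{PROP:key} gives no information on them, since every point lies on a rational curve.
\end{enumerate}

\end{document}
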